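\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Av}{\mathcal A}
\newcommand{\Pol}{\mathcal P}
\DeclareMathOperator{\Ent}{Ent}

\title{$\Lambda(p)$ Sets with Every Critical Exponent\\ Between One and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set $E$ of integers is a $\Lambda(p)$ set, for $p>1$, if the $L_p$ and $L_1$ norms are equivalent on the trigonometric polynomials with frequencies in $E$. We prove that, for every $1<q\leq2$, there is a set of integers which is a $\Lambda(p)$ set for every $p<q$ and is not a $\Lambda(q)$ set. Consequently the classes $\Lambda(p)$, $1\leq p\leq2$, are all distinct. This is the counterpart, below the exponent two, of Bourgain's solution of Rudin's $\Lambda(p)$ problem. The case $q=2$ gives a set which is $\Lambda(p)$ for every $p<2$ but is not $\Lambda(2)$.

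The proof begins with a weighted norm inequality at a very small exponent, which comes from a sparse system of linear equations on the frequencies. We then raise the exponent in steps. At each step, a selection theorem for bounded orthonormal systems and an entropy argument produce a norm comparison in small groups of variables, and a sampling argument turns it into the weighted inequality at a larger exponent. As a consequence, $L_1(\T)$ has a continuum of pairwise nonisomorphic reflexive translation-invariant subspaces.
\end{abstract}

\section{Introduction}

On a probability space the $L_p$ norm of a function increases with $p$. For trigonometric polynomials with a sufficiently thin spectrum this inequality can be reversed, up to a constant. The familiar proofs of such reversals pass through $L_2$, where the norm can be read from the coefficients, and they therefore compare the $L_1$ and $L_2$ norms as well. Is there a spectrum on which the $L_p$ norms are equivalent up to a prescribed exponent smaller than two, and no further?

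Throughout the paper, $\T=\mathbb R/\Z$, $e(x)=e^{2\pi ix}$, and $[n]=\{1,\ldots,n\}$. Tori and finite groups carry their uniform probability measures, and
$$
\|f\|_p=\left(\int|f|^p\right)^{\frac1p}
$$
for all $p>0$. For $E\subset\Z^n$, we denote by $\Pol_E$ the complex linear span of the characters $e(\xi\cdot x)$, $\xi\in E$. For $p>1$, we let $\Lambda_p(E)$ be the least constant such that
$$
\|f\|_p\leq\Lambda_p(E)\|f\|_1
$$
for every $f\in\Pol_E$, and $E$ is a $\Lambda(p)$ set if this constant is finite. For $0<p\leq1$ one uses $\|f\|_{p/2}$ in place of $\|f\|_1$, and H\"older's inequality shows that the classes decrease as $p$ increases. The symbol $\E_i$ denotes the average over a finite index set, all logarithms are natural, and $c$ and $C$ denote positive constants which may change from line to line.

Rudin \cite{Rudin} introduced these classes and asked whether they differ for different exponents. Bourgain \cite{Bourgain} proved that for every $p>2$ there is a $\Lambda(p)$ set which is not $\Lambda(r)$ for any $r>p$, and Talagrand \cite{Talagrand95} gave another proof. Below two the answer must take a different form. Bachelis and Ebenstein \cite{BE}, using a theorem of Rosenthal \cite{Rosenthal}, showed that a $\Lambda(p)$ set with $1\leq p<2$ is always $\Lambda(p+\epsilon)$ for some $\epsilon>0$; see also Hare \cite{Hare}. Thus, if $E$ is $\Lambda(1)$ but not $\Lambda(2)$, the exponents for which $E$ is $\Lambda(p)$ form an interval $(0,q)$ with $1<q\leq2$. Their theorem does not say whether any such interval occurs. We prove that all of them do.

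\begin{theorem}\label{thm:main}
Let $1<q\leq2$. There is a set $E\subset\Z$ which is a $\Lambda(p)$ set for every $p<q$ and is not a $\Lambda(q)$ set. Moreover, for every $1<p<q$ there are constants $C,c>0$, depending only on $p$ and $q$, such that for all sufficiently large $n$ some set $E_n\subset\{0,1\}^n$ satisfies
\begin{equation}\label{eq:finite}
\Lambda_p(E_n)\leq C\quad\text{and}\quad\Lambda_q(E_n)\geq e^{cn}.
\end{equation}
\end{theorem}

Together with Bourgain's theorem, this shows that the classes $\Lambda(p)$ and $\Lambda(q)$ in $\Z$ are different whenever $1\leq p<q<\infty$. Since $|E_n|\leq2^n$, the constant in \eqref{eq:finite} passes from a bounded quantity to a power of the cardinality between two exponents which may be arbitrarily close.

\subsection{Earlier work and the sources of the method}

The problems about $\Lambda(p)$ sets with $p\leq2$ are surveyed in \cite{BourgainSurvey} and \cite[Section 6]{Blei}. We know of no published example of a $\Lambda(1)$ set which is not $\Lambda(2)$.

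The closest quantitative results are the selection theorems of Bourgain and Talagrand \cite{Talagrand98}, of Gu\'edon, Mendelson, Pajor, and Tomczak-Jaegermann \cite{GMPT}, and of Burstein, Iosevich, and Krause \cite{BIK}. They compare the $L_1$ and $L_2$ norms on a large subset of a bounded orthonormal system, with a factor that grows with the size of the system. We apply them only to groups whose order is fixed while $n$ tends to infinity. The following statement is the only nonelementary result which we assume. It follows from \cite[Theorem 3]{GMPT}, and \cite[Theorem 1.1]{BIK} gives it with $\log M$ in place of $(\log M)^3$.

\begin{theorem}[\cite{GMPT,BIK}]\label{thm:selection}
There is an absolute constant $C$ with the following property. For every abelian group of order $M$ and every integer $2\leq k\leq\frac M2$, there is a set $Q$ of at most $k$ characters such that
$$
\|\phi\|_2\leq C\sqrt{\frac Mk}\,(\log M)^3\|\phi\|_1
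$$
whenever the Fourier coefficients of $\phi$ vanish on $Q$.
\end{theorem}

Several devices come from coding theory and pseudorandomness. The matrix in Section~\ref{sec:base} is a sparse parity-check matrix of the kind studied by Gallager \cite{Gallager} and by Sipser and Spielman \cite{SS}, and the spectral gap of functions invariant under the dual of a code was exploited by Khot and Naor \cite{KN}. Lemma~\ref{lem:sampler} is the standard random construction of an averaging sampler; see Zuckerman \cite{Zuckerman}. Section~\ref{sec:entropy} uses a design and a hybrid argument of Nisan and Wigderson \cite{NW}, in a form dual to Trevisan's extractor \cite{Trevisan} and close in purpose to the lossless condensers of Ta-Shma, Umans, and Zuckerman \cite{TUZ}. We prove the versions that we need.

\subsection{How the proof is organized}

Section~\ref{sec:gluing} reduces the theorem to finite sets. The whole cube $\{0,1\}^n$ satisfies the second inequality in \eqref{eq:finite}, as the function $\prod_i(1+e(x_i))$ shows. We have to remove enough frequencies to obtain the first inequality without losing the second.

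In Section~\ref{sec:base} we impose a small proportion of $n$ linear equations on the frequencies. This gives a norm comparison at a very small exponent $p$. The comparison survives when $|f|^p$ is multiplied by a slowly varying weight, and this weighted form is the one that we propagate.

Why should weights help to raise the exponent? We would like to multiply $|f|^p$ by $|f|^{pg}$, for a small $g>0$, but this weight does not vary slowly. In Section~\ref{sec:raising} we replace it by a mixture of powers of local averages of $|f|^p$, taken over groups of variables of bounded size. If the groups are good samples, the mixture varies slowly, with an error which is a negative power of the number of groups per variable. What we lose is the constant in a local comparison between the exponents $p$ and $p(1+g)$.

Sections~\ref{sec:entropy} and~\ref{sec:local} enforce that comparison by removing more frequencies. For a large parameter $M$, the local constant is $M^{Ag}$, and we can afford $M^{\gamma/2}$ groups per variable. The exponents $A$ and $\gamma$ do not depend on the constants from earlier steps. We can therefore keep $g$ fixed, and in Section~\ref{sec:iteration} we reach any given exponent below $q$ in finitely many steps.

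\section{From finite sets to a set of integers}\label{sec:gluing}

For $p<2$, a uniform bound on several sets does not pass to their union by the triangle inequality. We use a tail estimate which comes from translation invariance. Fix $1<p\leq2$, and put
$$
\sigma(f)=\int\min(|f|^2,1)\quad\text{and}\quad\tau(f)=\int_{\{|f|>1\}}|f|^p.
$$

\begin{lemma}\label{lem:tail}
Suppose that $E\subset\Z^n$ and $\Lambda_p(E)\leq K$, where $K\geq1$. There are constants $0<\sigma_0<1$ and $C$, depending only on $p$ and $K$, such that $\tau(f)\leq C\sigma(f)$ for every $f\in\Pol_E$ with $\sigma(f)\leq\sigma_0$.
\end{lemma}

\begin{proof}
Let $\delta=(2K)^{-p/(p-1)}$. For $S\in\Pol_E$, H\"older's inequality and the bound $\|S\|_1\geq K^{-1}\|S\|_p$ show that $|S|\geq(2K)^{-1}\|S\|_p$ on a set of measure at least $\delta$. Thus $\sigma(S)<\delta$ implies $\|S\|_p\leq2K$.

Take $\sigma_0=\frac\delta{10}$, assume that $f\neq0$, and let $m=\lfloor\sigma_0/\sigma(f)\rfloor$. With independent uniform signs $\varepsilon_i$ and independent uniform points $y_i\in\T^n$, put
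$$
X_i(x)=\varepsilon_if(x+y_i)\quad\text{and}\quad S=\sum_{i=1}^mX_i\in\Pol_E.
$$
For each $x$ the variables $X_i(x)$ are independent and symmetric, and
$$
\min(|S|^2,1)\leq\Big|\sum_iX_i1_{\{|X_i|\leq1\}}\Big|^2+\sum_i1_{\{|X_i|>1\}}.
$$
Hence $\E\sigma(S)\leq m\sigma(f)\leq\sigma_0$, and $\|S\|_p\leq2K$ with probability at least $\frac9{10}$.

Let $\Omega_i$ be the set where $|X_i|>1$, $|S|\geq|X_i|$, and $|X_j|\leq1$ for all $j\neq i$. These sets are disjoint, so $Z=\sum_i\int_{\Omega_i}|X_i|^p$ is at most $\|S\|_p^p$, and it is also at most $m\tau(f)$. At each point, at least one of the two values of $\varepsilon_i$ gives $|S|\geq|X_i|$, and therefore
$$
\E Z\geq\frac12(1-m\sigma(f))m\tau(f)\geq\frac14m\tau(f).
$$
It follows that $Z\geq\frac18m\tau(f)$ with probability at least $\frac18$. The two events intersect, so $m\tau(f)\leq8(2K)^p$. Since $m\geq\frac{\sigma_0}{2\sigma(f)}$, the lemma follows.
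\end{proof}

\begin{proposition}\label{prop:gluing}
Let $D_j\subset\Z^{n_j}$, $j\geq1$, be nonempty finite sets. There is a set $E\subset\Z$ such that, for every $1<p\leq2$, the set $E$ is $\Lambda(p)$ if and only if $\sup_j\Lambda_p(D_j)<\infty$.
\end{proposition}

\begin{proof}
Place $\widetilde D_j=\{1\}\times D_j$ in the $j$th summand of $\bigoplus_j\Z^{1+n_j}$, and let $\widetilde E$ be the union of these sets. We first prove the assertion for $\widetilde E$. Clearly $\Lambda_p(\widetilde E)\geq\Lambda_p(D_j)$. Conversely, suppose that $\Lambda_p(D_j)\leq K$ for all $j$. A nonzero polynomial with spectrum in $\widetilde E$ is a finite sum $f=\sum_je(\theta_j)f_j(x_j)$ of independent symmetric variables, where $f_j\in\Pol_{D_j}$. Multiply it by a constant so that $\sum_j\sigma(f_j)=\sigma_0$. Then $Y=\sum_j\min(|f_j|^2,1)$ satisfies $\int Y=\sigma_0$ and $\int Y^2\leq2\sigma_0$. Khintchine's inequality, Lemma~\ref{lem:tail}, and H\"older's inequality give
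$$
\|f\|_p^p\leq\int\Big(\sum_j|f_j|^2\Big)^{\frac p2}\leq\sigma_0^{p/2}+\sum_j\tau(f_j)\leq C
$$
and
$$
\|f\|_1\geq c\int Y^{\frac12}\geq c\Big(\int Y\Big)^{\frac32}\Big(\int Y^2\Big)^{-\frac12}\geq\frac{c\sigma_0}{\sqrt2}.
$$
Thus $\widetilde E$ is a $\Lambda(p)$ set.

To pass to $\Z$, let $D\subset\Z^{1+d}$ be finite. As $N\to\infty$, the map $\xi\mapsto\sum_{i=0}^dN^i\xi_i$ becomes injective on $D$, and the distribution of $(x,Nx,\ldots,N^dx)$ converges weakly to the uniform measure on $\T^{1+d}$. The functions $|f|^r$, with $f\in\Pol_D$, $\|f\|_2=1$, and $1\leq r\leq2$, form a compact subset of $C(\T^{1+d})$, on which the integral is bounded away from zero. For large $N$, therefore, this map changes all these $L_r$ norms on $\Pol_D$ by factors uniformly close to one.

We now define a homomorphism $\pi$ into $\Z$, one summand at a time. Suppose that it has been defined on the first $j-1$ summands, is injective on $T=\{0\}\cup\widetilde D_1\cup\cdots\cup\widetilde D_{j-1}$, and changes the $L_r$ norms on $\Pol_T$, $1\leq r\leq2$, by a factor of at most $\prod_{i<j}(1+2^{-i})$ in either direction. Since $\Pol_T$ contains the constants, Fubini's theorem gives the same bound for $\pi\times\mathrm{id}$ on $\Pol_{T\cup\widetilde D_j}$. Applying the preceding paragraph to the image of $T\cup\widetilde D_j$ in $\Z\times\Z^{1+n_j}$, we extend $\pi$ to the next summand at the cost of a factor $1+2^{-j}$. The product of these factors converges, so $E=\pi(\widetilde E)$ has the required property.
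\end{proof}

\section{A weighted inequality at a small exponent}\label{sec:base}

From now on $q\in(1,2]$ is fixed. Put
$$
\rho=\frac{\|1+e(x)\|_q}{\|1+e(x)\|_1}>1.
$$

\begin{lemma}\label{lem:matrix}
There are $0<\delta<1$ and $n_0$ such that, for every $n\geq n_0$, there is an integer matrix $H$ with $n$ columns and the following properties. The vector $H\xi$ takes at most $\rho^{n/2}$ values for $\xi\in\{0,1\}^n$, and every nonzero $\xi\in\Z^n$ with $H\xi=0$ has at least $\delta n$ nonzero coordinates.
\end{lemma}

\begin{proof}
Choose $0<\epsilon<1$ so small that $m=\lceil\epsilon n\rceil$ satisfies $\binom{4n+m}{m}\leq\rho^{n/2}$ for all large $n$. Let each column of $H$ be the sum of four standard basis vectors of $\Z^m$, all chosen independently and uniformly. For $\xi\in\{0,1\}^n$, the vector $H\xi$ has nonnegative integer entries with sum at most $4n$, which proves the first property.

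If $H\xi=0$ and $\xi$ has exactly $k\geq1$ nonzero coordinates, no row can occur exactly once among the $4k$ choices made for the corresponding columns. These choices therefore lie in at most $2k$ rows. For $2k\leq m$, the probability that this happens for some $k$ columns is at most
$$
\binom nk\binom m{2k}\left(\frac{2k}m\right)^{4k}\leq\left(\frac{4e^3nk}{m^2}\right)^k.
$$
For $k\leq\delta n$, where $\delta=\epsilon^2/250$, this is at most $3^{-k}$. The sum of these bounds is less than one.
\end{proof}

Fix such a matrix for each $n\geq n_0$. We call a function $u$ on $\T^n$ \emph{invariant} if $u(x+H^{\mathsf T}y)=u(x)$ for all $y\in\T^m$. Its Fourier coefficients then vanish outside the kernel of $H$. If $H$ is constant on $E$, then $|f|$ is invariant for every $f\in\Pol_E$.

For $V\subset[n]$, let $\Av_V$ denote integration in the variables indexed by $V$. This operator preserves invariance. A \emph{system of weights} on a finite family $(V_i)_{i\in I}$ of subsets of $[n]$ consists of nonnegative continuous invariant functions $w_i$ with $\Av_{V_i}w_i=w_i$. Repetitions among the sets are permitted.

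\begin{definition}\label{def:stable}
Let $p>0$ and $K\geq1$. A set $E\subset\{0,1\}^n$ on which $H$ is constant is \emph{$(p,K)$-stable} if there is a family $(V_i)_{i\in I}$, with $1\leq|I|\leq Kn$ and $1\leq|V_i|\leq K$, such that
\begin{equation}\label{eq:stable}
\int|f|^pw\leq K\big\||f|^pw\big\|_{\frac12}+K\,\E_i\int|f|^p|w_i-w|
\end{equation}
for every $f\in\Pol_E$ and every system of weights $(w_i)$ on this family, where $w=\E_iw_i$.

A sequence of sets $E_n\subset\{0,1\}^n$, $n\geq n_0$, is \emph{good at $p$} if there are $K\geq1$ and $c>0$ such that every $E_n$ is $(p,K)$-stable and satisfies $\Lambda_q(E_n)\geq e^{cn}$.
\end{definition}

Taking all the weights equal to one, we obtain $\|f\|_p^p\leq K\|f\|_{p/2}^p$. In particular, a $(p,K)$-stable set satisfies
\begin{equation}\label{eq:stable-lambda}
\Lambda_p(E)\leq K\qquad\text{if }1<p\leq2.
\end{equation}

\begin{proposition}\label{prop:base}
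There is a sequence which is good at some exponent $p\in(0,1)$.
\end{proposition}

\begin{proof}
Let $F=\prod_{i=1}^n(1+e(x_i))$, so that $\|F\|_q=\rho^n\|F\|_1$. The part of $F$ with frequencies satisfying $H\xi=b$ is
$$
F_b(x)=\int_{\T^m}F(x+H^{\mathsf T}y)e(-b\cdot y)\,dy,
$$
and hence $\|F_b\|_1\leq\|F\|_1$. There are at most $\rho^{n/2}$ nonzero parts, so one of them has $\|F_b\|_q\geq\rho^{-n/2}\|F\|_q$. For this $b$, the set $E_n=\{\xi\in\{0,1\}^n:H\xi=b\}$ satisfies $\Lambda_q(E_n)\geq\rho^{n/2}$.

For $0\leq t\leq1$ we have $|\cos\pi x|\leq|1+te(x)|\leq2$. By dominated convergence, $|1+te(x)|^{p/2}$ tends to one in $L_2(\T)$ as $p\to0$, uniformly in $t$. After a translation and a multiplication by a constant, every nonzero function $|a+be(x)|$ has the form $|1+te(x)|$. We can therefore fix $0<p<1$, depending only on $\delta$, such that every function $u=|a+be(x)|^{p/2}$ satisfies
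\begin{equation}\label{eq:variance}
\Big\|u-\int u\Big\|_2^2\leq\frac\delta4\|u\|_2^2.
\end{equation}

Take the family $V_i=\{i\}$, $i\in[n]$. Given $f\in\Pol_{E_n}$ and a system of weights, put $\phi=(|f|^pw)^{1/2}$ and $\phi_i=(|f|^pw_i)^{1/2}$. Since $\phi$ is invariant, Parseval's identity and Lemma~\ref{lem:matrix} show that
$$
\delta\big(\|\phi\|_2^2-\|\phi\|_1^2\big)\leq\E_i\|\phi-\Av_{V_i}\phi\|_2^2
\leq2\E_i\|\phi-\phi_i\|_2^2+2\E_i\|\phi_i-\Av_{V_i}\phi_i\|_2^2.
$$
We have $\|\phi-\phi_i\|_2^2\leq\int|f|^p|w_i-w|$. As a function of $x_i$, the polynomial $f$ has the form $a+be(x_i)$ and the weight $w_i$ is constant. Thus \eqref{eq:variance} bounds the last term by $\frac\delta2\E_i\|\phi_i\|_2^2=\frac\delta2\|\phi\|_2^2$. Absorbing it, we obtain \eqref{eq:stable} with $K=\frac4\delta$.
\end{proof}

\section{Raising the exponent by sampling}\label{sec:raising}

We combine the sets $V_i$ into larger groups by random sampling. It is important that the size of a sample is only logarithmic in the parameter $B$ below, and does not depend on $|I|$.

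\begin{lemma}\label{lem:sampler}
Let $I$ be a nonempty finite set, let $B$ be a positive integer, and let $|J|=B|I|$. If $\eta>0$ and $L>2\eta^{-2}\log(2eB)$ is an integer, there are indices $i(j,l)\in I$, for $j\in J$ and $l\in[L]$, with the following property. For every choice of signs $(\varepsilon_i)_{i\in I}$, the inequality
$$
\E_l\varepsilon_{i(j,l)}-\E_i\varepsilon_i\leq\eta
$$
fails for fewer than $|I|$ values of $j$.
\end{lemma}

\begin{proof}
Choose the indices independently and uniformly. For fixed signs and fixed $j$, Hoeffding's inequality bounds the probability of failure by $e^{-\eta^2L/2}$. The probability that some choice of signs has $|I|$ failures is therefore at most
$$
2^{|I|}\binom{B|I|}{|I|}e^{-\eta^2L|I|/2}\leq\big(2eBe^{-\eta^2L/2}\big)^{|I|}<1,
$$
which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:raising}
Let $E\subset\{0,1\}^n$ be $(p,K)$-stable, and let $B$ be a positive integer. There is a family $(U_j)_{j\in J}$ of nonempty subsets of $[n]$, with
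$$
|J|\leq BKn\quad\text{and}\quad|U_j|\leq9K^3\log(2eB),
$$
which has the following property. Suppose that $0<g\leq1$, $D\geq1$, and $72K^2D^2\leq B$. If $E'\subset E$ and
\begin{equation}\label{eq:local-hypothesis}
\Av_{U_j}|f|^{p(1+g)}\leq D\big(\Av_{U_j}|f|^p\big)^{1+g}
\end{equation}
everywhere on $\T^n$, for all $f\in\Pol_{E'}$ and $j\in J$, then $E'$ is $(p(1+g),K')$-stable, where $K'$ depends only on $K$ and $B$.
\end{proposition}

\begin{proof}
Let $(V_i)_{i\in I}$ be the family in Definition~\ref{def:stable}. Apply Lemma~\ref{lem:sampler} with $\eta=\frac1{2K}$ and $L=\lfloor8K^2\log(2eB)\rfloor+1$, and put $U_j=\bigcup_{l}V_{i(j,l)}$. This family has the stated size bounds.

Let $f\in\Pol_{E'}$, let $(v_j)$ be a system of weights on $(U_j)$, and write $v=\E_jv_j$, $u=|f|^p$, and $\theta=\frac1{1+g}$. We may assume that $\int u^{1+g}v=1$. Put
$$
\Theta=\|u^{1+g}v\|_{\frac12}\quad\text{and}\quad\Omega=\E_j\int u^{1+g}|v_j-v|.
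$$
It suffices to prove that $\Theta+\Omega\geq\frac1B$, which is \eqref{eq:stable} for the new exponent and the new family, with constant $B$.

We first construct weights on the old family. Define
$$
F_j=\Av_{U_j}u,\qquad a_j=F_j^gv_j,\qquad w_i=|I|\,\E_j\E_l\,a_j1_{\{i(j,l)=i\}}.
$$
The function $a_j$ is invariant and does not depend on the variables in $U_j$, and it contributes to $w_i$ only if $V_i\subset U_j$. Thus $(w_i)$ is a system of weights on $(V_i)$, with mean $w=\E_ja_j$. Let $R=\E_jF_j^{1+g}v_j$. Integrating first in the variables of $U_j$, and then using Jensen's inequality and \eqref{eq:local-hypothesis}, we find that
\begin{equation}\label{eq:mass}
\frac1D\leq\int uw=\int R\leq1.
\end{equation}

H\"older's inequality in $j$ gives $w\leq v^\theta R^{1-\theta}$, that is, $uw\leq(u^{1+g}v)^\theta R^{1-\theta}$. Since $\|R\|_{1/2}\leq1$, another application of H\"older's inequality shows that
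\begin{equation}\label{eq:half-norm}
\|uw\|_{\frac12}\leq\Theta^\theta.
\end{equation}

To estimate the last term in \eqref{eq:stable}, fix a point of $\T^n$, and choose signs with $\varepsilon_i(w_i-w)=|w_i-w|$ at that point. Let $J_0$ be the exceptional set for these signs in Lemma~\ref{lem:sampler}. Then
$$
\E_i|w_i-w|=\E_j\,a_j\big(\E_l\varepsilon_{i(j,l)}-\E_i\varepsilon_i\big)\leq\eta w+2\E_j\,a_j1_{J_0}(j).
$$
Since $|J_0|\leq\frac{|J|}B$, H\"older's inequality gives
$$
\E_j\,a_j1_{J_0}(j)\leq R^{1-\theta}\big(\E_j\,v_j1_{J_0}(j)\big)^\theta
\leq R^{1-\theta}\Big(\frac vB+\E_j|v_j-v|\Big)^\theta.
$$
The set $J_0$ depends on the point, but it no longer appears in this bound. Multiplying by $u$, integrating, and using H\"older's inequality and \eqref{eq:mass}, we obtain
\begin{equation}\label{eq:oscillation}
\E_i\int u|w_i-w|\leq\eta\int uw+2\Big(\frac1B+\Omega\Big)^\theta.
\end{equation}

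We insert \eqref{eq:half-norm} and \eqref{eq:oscillation} into \eqref{eq:stable}. Because $K\eta=\frac12$, the first term of \eqref{eq:oscillation} can be absorbed, and \eqref{eq:mass} gives
$$
\frac1{2D}\leq3K\Big(\Theta+\Omega+\frac1B\Big)^\theta.
$$
As $\theta\geq\frac12$, it follows that $\Theta+\Omega+\frac1B\geq(6KD)^{-2}\geq\frac2B$, as required.
\end{proof}

\section{Entropy along a small family of subspaces}\label{sec:entropy}

We next prepare the local comparison \eqref{eq:local-hypothesis}. For a probability density $\mu$ on a finite vector space, write $\Ent(\mu)=\int\mu\log\mu$. For a subspace $W$, let $\Av_W$ denote averaging over the cosets of $W$, and put
$$
d(\mu,W)=\Ent(\mu)-\Ent(\Av_W\mu)=\int\mu\log\frac{\mu}{\Av_W\mu}.
$$
This is the mean of the entropies of the normalized restrictions of $\mu$ to the cosets, each coset being weighted by its mass. We shall use three elementary facts:
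\begin{align}
d(\mu,W+Z)&=d(\mu,Z)+d(\Av_Z\mu,W),\label{eq:chain}\\
d(\Av_Z\mu,W)&\leq d(\mu,W),\label{eq:monotone}\\
e^{-d(\mu,W)}&\leq\|\Av_W\sqrt\mu\|_2^2.\label{eq:hellinger}
\end{align}
The first follows from the definition, and the second from the joint convexity and translation invariance of relative entropy. For the third, the inequalities of Jensen and Cauchy--Schwarz give
$$
e^{-d(\mu,W)/2}\leq\int\sqrt\mu\sqrt{\Av_W\mu}=\int(\Av_W\sqrt\mu)\sqrt{\Av_W\mu}\leq\|\Av_W\sqrt\mu\|_2.
$$

Let $\ell$ be a prime, let $P$ be the least prime greater than $2^\ell$, so that $P<2^{\ell+1}$, and set
\begin{equation}\label{eq:parameters}
t=\ell^2\quad\text{and}\quad M=P^t.
\end{equation}
Then $2^{\ell^3}\leq M\leq2^{2\ell^3}$. Let $1\leq k\leq\ell^4$. We identify $\{0,1\}^\ell$ with $\{0,\ldots,2^\ell-1\}\subset\F_P$, and for $\omega$ in this set we put
$$
h(\omega)=(1,\omega,\ldots,\omega^{k-1})\in\F_P^k.
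$$
Let $S_1,\ldots,S_t\subset\F_\ell^2$ be the graphs of the affine functions on $\F_\ell$. Each has $\ell$ points, which we order by their first coordinates, and two of them share at most one point. For each of the $2^{\ell^2}$ maps $\psi:\F_\ell^2\to\{0,1\}$, define
$$
h_i(\psi)=h(\psi|_{S_i})\quad\text{and}\quad W_\psi=\operatorname{span}\{h_1(\psi),\ldots,h_t(\psi)\}.
$$
There are only $M^{o(1)}$ of these subspaces. Nevertheless, every sufficiently concentrated density has almost the maximal entropy $\log M$ along one of them.

\begin{lemma}\label{lem:entropy}
Let $0<\beta<1$, and let $\ell$ be sufficiently large in terms of $\beta$. If a probability density $\mu$ on $\F_P^k$ satisfies $d(\mu,W_\psi)\leq(1-\beta)\log M$ for every $\psi$, then $\|\mu\|_{1/2}\geq M^{-3}$.
\end{lemma}

\begin{proof}
Let $Z_i(\psi)$ be the span of the vectors $h_j(\psi)$ with $j<i$. By \eqref{eq:chain},
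$$
d(\mu,W_\psi)=\sum_{i=1}^td\big(\Av_{Z_i(\psi)}\mu,\F_Ph_i(\psi)\big).
$$
Averaging over $\psi$, we find an index $i$, and values of $\psi$ outside $S_i$, for which the mean of the $i$th term over $\omega=\psi|_{S_i}$ is at most $(1-\beta)\log P$.

With these values fixed, each $h_j(\psi)$ with $j<i$ depends on at most one bit of $\omega$, and so takes at most two values. Let $Z$ be the span of all these values. Then $|Z|\leq M^2$, and $Z$ contains $Z_i(\psi)$ for every $\omega$. By \eqref{eq:monotone},
$$
\E_\omega d\big(\Av_Z\mu,\F_Ph(\omega)\big)\leq(1-\beta)\log P.
$$
Put $\phi=\sqrt{\Av_Z\mu}$, so that $\|\phi\|_2=1$. Jensen's inequality and \eqref{eq:hellinger} show that
$$
P^{\beta-1}\leq\E_\omega\|\Av_{\F_Ph(\omega)}\phi\|_2^2
=\sum_{\zeta\in\F_P^k}|\widehat\phi(\zeta)|^2\,\mathbb P_\omega\{\zeta\cdot h(\omega)=0\}.
$$
For $\zeta\neq0$, the polynomial $\zeta\cdot h(\omega)$ has fewer than $k$ roots. The right side is therefore at most $\|\phi\|_1^2+2\ell^4/P$, and for large $\ell$ we obtain $\|\phi\|_1^2\geq\frac1P$. Finally, subadditivity of the square root gives $\phi\leq|Z|^{1/2}\Av_Z\sqrt\mu$, so that $\|\mu\|_{1/2}\geq(P|Z|)^{-1}\geq M^{-3}$.
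\end{proof}

\section{A local norm comparison and its cost}\label{sec:local}

We apply Theorem~\ref{thm:selection} along each of the subspaces $W_\psi$, removing a proportion of about $M^{-a}$ of its characters. The exponent $\frac2{1+a}$ separates two effects of this operation. Below it, the removal limits the entropy of every remaining function. Above it, the removal changes a given function very little.

\begin{proposition}\label{prop:local}
Let $1<p_*<q$. There are $A,\gamma>0$ and $s\in(1,q)$, depending only on $p_*$ and $q$, such that the following holds for every sufficiently large prime $\ell$, with $M$ as in \eqref{eq:parameters}. For every $n$, every finite family $(U_j)_{j\in J}$ of subsets of $[n]$ with $1\leq|U_j|\leq\ell^4$, and every nonzero $f_0\in\Pol_{\{0,1\}^n}$, there is a set $\Gamma\subset\{0,1\}^n$ with two properties. First,
\begin{equation}\label{eq:local}
\Av_{U_j}|f|^{p(1+g)}\leq M^{Ag}\big(\Av_{U_j}|f|^p\big)^{1+g}
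\end{equation}
for all $f\in\Pol_\Gamma$, all $j\in J$, and all $p,g>0$ with $p(1+g)\leq p_*$. Second, the orthogonal projection $f_1$ of $f_0$ onto $\Pol_\Gamma$ is nonzero and satisfies
\begin{equation}\label{eq:cost}
\frac{\|f_1\|_q}{\|f_1\|_s}\geq\exp\big(-|J|M^{-\gamma}\big)\frac{\|f_0\|_q}{\|f_0\|_s}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $r$, $a$, and $s$ with
$$
p_*<r<\frac2{1+a}<s<q.
$$
Then $0<a<1$, and the equations
$$
\frac{ar}{2-r}=1-2\beta\quad\text{and}\quad\frac{s(1+a)}2=1+2\gamma
$$
define positive numbers $\beta$ and $\gamma$. By Theorem~\ref{thm:selection}, there is a set $Q\subset\F_P^t$ with $|Q|\leq M^{1-a}$ such that
$$
\|\phi\|_2^2\leq CM^a(\log M)^6\|\phi\|_r^2
$$
for every function $\phi$ on $\F_P^t$ whose spectrum avoids $Q$. Multiplication by a character gives the same bound for every translate of $Q$. For such a nonzero $\phi$, Jensen's inequality shows that the density $\mu=|\phi|^r/\|\phi\|_r^r$ satisfies
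\begin{equation}\label{eq:line-entropy}
\Ent(\mu)\leq\frac r{2-r}\log\int\mu^{\frac2r}
=\frac r{2-r}\log\frac{\|\phi\|_2^2}{\|\phi\|_r^2}\leq(1-\beta)\log M
\end{equation}
when $\ell$ is large.

For each $j$, identify $\F_P^{U_j}$ with $\F_P^k$, where $k=|U_j|$, and embed it in $\T^n$ by $y\mapsto y/P$, with zero coordinates outside $U_j$. For each pair $\alpha=(j,\psi)$, define homomorphisms $\iota_\alpha:\F_P^t\to\T^n$ and $\pi_\alpha:\Z^n\to\F_P^t$ by
$$
\iota_\alpha(z)=\frac1P\sum_{i=1}^tz_ih_i(\psi)\quad\text{and}\quad
e(\xi\cdot\iota_\alpha(z))=e\Big(\frac{z\cdot\pi_\alpha(\xi)}P\Big).
$$
There are $N=2^{\ell^2}|J|$ such pairs. Choose independent uniform points $b_\alpha\in\F_P^t$, and put
$$
\Gamma=\{\xi\in\{0,1\}^n:\pi_\alpha(\xi)\notin Q+b_\alpha\text{ for every }\alpha\}.
$$

We show that \eqref{eq:local} holds for every choice of these points. Fix $f\in\Pol_\Gamma$, $j\in J$, and $x\in\T^n$, and consider the function $y\mapsto f(x+y/P)$ on $\F_P^{U_j}$. When a coset of $W_\psi$ is parametrized by $\F_P^t$, the spectrum of this function avoids $Q+b_\alpha$. The parametrization preserves the uniform measure even if it is not injective. Thus \eqref{eq:line-entropy} applies on each coset on which the function is not identically zero, and Lemma~\ref{lem:entropy} gives
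\begin{equation}\label{eq:discrete}
\E_y|f(x+y/P)|^r\leq M^3\big(\E_y|f(x+y/P)|^{\frac r2}\big)^2.
\end{equation}

These sums may be replaced by integrals. For $0<\lambda\leq2$, the function $|c_0+c_1e(\theta)|^\lambda$ has total variation at most $8\max(|c_0|,|c_1|)^\lambda$, and its integral is at least $\max(|c_0|,|c_1|)^\lambda$ by Jensen's formula. Its mean over any $P$ equally spaced points therefore lies between $1-\frac8P$ and $1+\frac8P$ times its integral. We apply this to the variables in $U_j$, one at a time. As there are at most $\ell^4$ of them, each mean in \eqref{eq:discrete} is within a factor of two of the corresponding integral when $\ell$ is large.

Let $G$ be the function on $\T^{U_j}$ obtained from $f$ by fixing the other variables, and assume that it is not identically zero. Since $\frac r2\leq p_*$, we have proved that
$$
\|G\|_r^r\leq8M^3\|G\|_{r/2}^r\leq M^4\|G\|_{p_*}^r.
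$$
By H\"older's inequality, $\log\|G\|_p$ is a convex function of $\frac1p$. For $0<p<p'\leq p_*$, it follows that
$$
\frac{\log\|G\|_{p'}-\log\|G\|_p}{\frac1p-\frac1{p'}}
\leq\frac{\log\|G\|_r-\log\|G\|_{p_*}}{\frac1{p_*}-\frac1r}\leq A\log M,
$$
where $A=\frac{4p_*}{r-p_*}$. With $p'=p(1+g)$, this is \eqref{eq:local}.

It remains to choose the points $b_\alpha$. Put $\epsilon=|Q|/M\leq M^{-a}$, and expand
\begin{equation}\label{eq:kappa}
1-1_Q(\zeta)=(1-\epsilon)\sum_{z\in\F_P^t}\kappa(z)e\Big(\frac{z\cdot\zeta}P\Big).
\end{equation}
Then $\kappa(0)=1$ and $\sum_{z\neq0}|\kappa(z)|^2=\frac\epsilon{1-\epsilon}\leq2M^{-a}$, so H\"older's inequality gives
$$
\sum_{z\neq0}|\kappa(z)|^s\leq M^{1-\frac s2}(2M^{-a})^{\frac s2}\leq2M^{-2\gamma}.
$$
Multiplying the expansions \eqref{eq:kappa}, we find that $\widetilde f=(1-\epsilon)^{-N}f_1$ is given by
$$
\widetilde f(x)=\sum_{(z_\alpha)}\Big(\prod_\alpha\kappa(z_\alpha)e\Big(-\frac{z_\alpha\cdot b_\alpha}P\Big)\Big)f_0\Big(x+\sum_\alpha\iota_\alpha(z_\alpha)\Big).
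$$
For fixed $x$, this is a Fourier expansion in the variables $b=(b_\alpha)$. Its constant term is $f_0(x)$, and hence $\E_b\|\widetilde f\|_q\geq\|f_0\|_q$. Since $s<2$, Parseval's identity also shows that
$$
\E_b|\widetilde f(x)|^s\leq\big(\E_b|\widetilde f(x)|^2\big)^{\frac s2}
\leq\sum_{(z_\alpha)}\Big(\prod_\alpha|\kappa(z_\alpha)|^s\Big)\Big|f_0\Big(x+\sum_\alpha\iota_\alpha(z_\alpha)\Big)\Big|^s.
$$
Integrating in $x$, and using $2^{1+\ell^2}\leq M^\gamma$ for large $\ell$, we obtain
$$
\E_b\|\widetilde f\|_s\leq(1+2M^{-2\gamma})^{\frac Ns}\|f_0\|_s\leq\exp\big(|J|M^{-\gamma}\big)\|f_0\|_s.
$$
For some $b$, the function $\widetilde f$ is nonzero and the ratio $\|\widetilde f\|_q/\|\widetilde f\|_s$ is at least the ratio of these two expectations. This choice gives \eqref{eq:cost}.
\end{proof}

\section{Iterating and proving the main theorem}\label{sec:iteration}

We now combine Propositions~\ref{prop:raising} and~\ref{prop:local}. The constants of a good sequence deteriorate at each step, but the permitted increase in the exponent does not depend on them.

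\begin{proposition}\label{prop:step}
Let $1<p_*<q$. There is $g_0>0$, depending only on $p_*$ and $q$, with the following property. If $(E_n)$ is good at $p$, $0<g\leq g_0$, and $p(1+g)\leq p_*$, then there are subsets $E_n'\subset E_n$ such that $(E_n')$ is good at $p(1+g)$.
\end{proposition}

\begin{proof}
Take $A$, $\gamma$, and $s$ from Proposition~\ref{prop:local}, and put $g_0=\min(1,\frac\gamma{8A})$. Let $K$ and $c$ be the constants of the given sequence, and choose nonzero $f_n\in\Pol_{E_n}$ with $\|f_n\|_q\geq e^{cn}\|f_n\|_1$. Since $1<s<q$, H\"older's inequality gives $\|f_n\|_s\leq\|f_n\|_1^\lambda\|f_n\|_q^{1-\lambda}$ for some $\lambda>0$ depending only on $s$ and $q$. Consequently,
$$
\|f_n\|_q\geq e^{\lambda cn}\|f_n\|_s.
$$

Let $B=\lceil M^{\gamma/2}\rceil$ and $D=M^{\gamma/8}$. Since $2^{\ell^3}\leq M\leq2^{2\ell^3}$, we can choose the prime $\ell$ so large that Proposition~\ref{prop:local} applies and
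$$
72K^2D^2\leq B,\qquad9K^3\log(2eB)\leq\ell^4,\qquad BKM^{-\gamma}\leq\frac{\lambda c}2.
$$
None of these conditions involves $n$.

For each $n$, Proposition~\ref{prop:raising} provides a family $(U_j)_{j\in J}$ with $|J|\leq BKn$ and $|U_j|\leq\ell^4$. Apply Proposition~\ref{prop:local} to this family and to $f_n$, and let $E_n'=E_n\cap\Gamma$. Because $M^{Ag}\leq D$, inequality \eqref{eq:local} implies \eqref{eq:local-hypothesis}. Hence $E_n'$ is $(p(1+g),K')$-stable, with $K'$ independent of $n$. The projection $f_n'$ of $f_n$ onto $\Pol_\Gamma$ belongs to $\Pol_{E_n'}$, and \eqref{eq:cost} gives
$$
\Lambda_q(E_n')\geq\frac{\|f_n'\|_q}{\|f_n'\|_s}\geq\exp\big(\lambda cn-BKnM^{-\gamma}\big)\geq e^{\lambda cn/2}.
$$
Thus $(E_n')$ is good at $p(1+g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1<p_1<p_2<\cdots$ be any sequence tending to $q$. Start with the sets of Proposition~\ref{prop:base}. Finitely many applications of Proposition~\ref{prop:step}, all with $p_*=p_1$, produce a sequence $(E_n^{(1)})$ which is good at $p_1$. Since $p_1\in(1,q)$ is arbitrary, this and \eqref{eq:stable-lambda} prove \eqref{eq:finite}.

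Continuing with $p_*=p_2,p_3,\ldots$, we obtain sets
$$
E_n^{(1)}\supset E_n^{(2)}\supset\cdots
$$
such that $(E_n^{(j)})$ is good at $p_j$ for each $j$. Choose $n_j$ so large that $D_j=E_{n_j}^{(j)}$ satisfies $\Lambda_q(D_j)\geq j$. For fixed $i$ and all $j\geq i$, we have $D_j\subset E_{n_j}^{(i)}$, so \eqref{eq:stable-lambda} bounds $\Lambda_{p_i}(D_j)$ independently of $j$. The remaining sets $D_1,\ldots,D_{i-1}$ are finite, and therefore $\sup_j\Lambda_{p_i}(D_j)<\infty$.

The set $E\subset\Z$ given by Proposition~\ref{prop:gluing} is thus $\Lambda(p_i)$ for every $i$, and hence $\Lambda(p)$ for every $p<q$. It is not $\Lambda(q)$, because $\sup_j\Lambda_q(D_j)=\infty$.
\end{proof}

\section{Reflexive invariant subspaces of \texorpdfstring{$L_1$}{L1}}

Let $X_E$ be the closure of $\Pol_E$ in $L_1(\T)$. If $E$ is a $\Lambda(2)$ set, then $X_E$ is isomorphic to a Hilbert space. The sets of Theorem~\ref{thm:main} give other reflexive spaces, which can be distinguished by their type. Recall that a Banach space has type $r$ if $\E\|\sum_i\varepsilon_ix_i\|\leq C(\sum_i\|x_i\|^r)^{1/r}$ for every finite sequence $(x_i)$, where the $\varepsilon_i$ are independent uniform signs.

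\begin{corollary}\label{cor:reflexive}
Let $1<q\leq2$, and let $E$ be as in Theorem~\ref{thm:main}. Then $X_E$ is reflexive, is not isomorphic to a Hilbert space, and has $q$ as the supremum of its types. In particular, $L_1(\T)$ has a continuum of pairwise nonisomorphic reflexive translation-invariant subspaces.
\end{corollary}

\begin{proof}
For $1<p<q$, the space $X_E$ is isomorphic to a subspace of $L_p$, so it is reflexive and has type $p$. Suppose that it has type $r>1$, and let $f\in\Pol_E$. Applying the definition to $m$ independent random translates of $f$, we obtain
\begin{equation}\label{eq:type}
\E|X_1+\cdots+X_m|\leq Cm^{\frac1r}\|f\|_1,
\end{equation}
where the $X_i$ are independent copies of $f$ multiplied by independent signs. By symmetry, the left side is at least $\E\max_i|X_i|$. If the set $\{|f|>\lambda\}$ has measure $\epsilon>0$, the choice $m=\lceil1/\epsilon\rceil$ gives $\lambda\epsilon^{1/r}\leq C\|f\|_1$. Thus $E$ is $\Lambda(p)$ for every $p<r$, and so $r\leq q$.

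If $r=2$, the central limit theorem and \eqref{eq:type} give $\|f\|_2\leq C\|f\|_1$, which is impossible because $E$ is not $\Lambda(q)$. Hence $X_E$ does not have type two, and it is not isomorphic to a Hilbert space. The last assertion follows because type is preserved by isomorphisms.
\end{proof}

\section{Further remarks}

The two kinds of restriction on the frequencies have different roles. The linear equations supply the only global estimate, and we use it at an exponent close to zero. The sets removed in Section~\ref{sec:local} determine how far that exponent can be raised. Only the power $\sqrt{M/k}$ in Theorem~\ref{thm:selection} matters for this purpose, since the logarithms are absorbed in \eqref{eq:line-entropy}.

We do not determine which critical exponents occur in $(0,1]$. The restriction $q>1$ is essential for our method. If $Q$ is nonempty, the multiplier in \eqref{eq:kappa} vanishes somewhere, and therefore $\sum_{z\neq0}|\kappa(z)|^s\geq1$ for every $s\leq1$. The proof of \eqref{eq:cost} needs this sum to be a negative power of $M$.

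We also do not treat groups of bounded exponent, such as the dual of the Cantor group. Sections~\ref{sec:raising} and~\ref{sec:entropy} use nothing specific to the circle. However, the initial estimate \eqref{eq:variance} depends on the fact that a nonzero polynomial vanishes only on a null set, which fails for Walsh polynomials.

Finally, the construction is probabilistic, and the constants in \eqref{eq:finite} deteriorate rapidly as $p$ approaches $q$. It would be interesting to know whether the intersection of the cube with a coset of a random lattice already has a critical exponent which varies continuously with the rate of the lattice.

\end{document}
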